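\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\Tu}{\mathcal T}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[Griffith's criterion at positive temperature]{Griffith's Criterion for Atomistic Crack Propagation at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{74R10, 74A25, 60K35, 82C24, 35R35}
\keywords{crystal lattices, crack propagation, lattice trapping, Langevin dynamics, hydrodynamic limit}

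\begin{abstract}
We study the overdamped Langevin dynamics of a scalar harmonic crystal, in two or three dimensions, with a cleavage plane of breakable bonds. At every positive temperature we prove that the crack obeys Griffith's criterion on the diffusive scale, with the surface free energy as toughness. The thresholds for growth and for healing coincide, however wide the lattice trapping range is at zero temperature.
\end{abstract}
\maketitle

\section{Introduction}

The theory of brittle failure rests on Griffith's criterion \cite{Griffith}: a crack advances when the elastic energy it releases exceeds the energy of the new surface. In a crystal this surface is created one bond at a time, and one would like to derive the criterion from the motion of the atoms. At zero temperature there is an obstruction, known as lattice trapping \cite{THR}. A crack can be stable for a whole interval of values of the stress intensity factor (SIF).

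Buze, Hudson and Ortner \cite{BHO19,BHO20} gave this phenomenon a mathematical framework. They described the equilibria of an anti-plane crack by a snaking bifurcation curve and, assuming that the curve exists, proved convergence rates for finite cells. Qian \cite{Qian} has since constructed the curve for one potential by a computer-assisted proof. Its unstable arcs are the barriers between consecutive positions of the tip, and \cite{BHO20} points to their thermal crossing as a subject for further work. The physical expectation \cite{Lawn,Rice} is that fluctuations carry the tip over the barriers, so that Griffith's criterion holds with a surface \emph{free} energy. We know of no proof of this for a lattice model. Discrete-to-continuum results such as \cite{FS} concern global minimisers, which do not see barriers, and the stochastic model of \cite{BWM} has random parameters but zero temperature.

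Here we prove this expectation for a scalar lattice with a cleavage plane. The cohesive law is an arbitrary symmetric well of finite range, the temperature is any positive number, and nothing is assumed about equilibria or saddle points. The scaling limit solves the heat equation, and the SIF on the moving front equals one constant $K_T$, determined by equilibrium statistical mechanics. In three dimensions the front may have any shape within the plane. Under the crack-tip loading of \cite{BHO20} with SIF $K$, the macroscopic tip lies at $X(K)\sqrt t$, where $X(K)$ has the sign of $K-K_T$.

In probabilistic terms this is a hydrodynamic limit for a gradient field \cite{FuSp} that is pinned on a hyperplane. The closest earlier results concern pinning in the bulk. Funaki and Sakagawa \cite{FuSa} derived a free boundary problem from the equilibrium measure, and Lacoin \cite{Lacoin} derived one from the dynamics of a one-dimensional interface with infinitely strong pinning. Our limit is a parabolic version of the thin one-phase problem \cite{CRS}, which also arises in boundary combustion \cite{PSS}.

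The main difficulty is that a block of side $\ell$ may need a time $\exp(C\ell^{d-1})$ to equilibrate, by which time fluctuations have spoiled its boundary values. Moreover, a fully open block can be metastable, so we cannot rely on fast mixing. We show instead that, in a larger cell, the dynamics quickly improves any moderate bound on the density with respect to equilibrium. This lets us carry a bonded cell along with the front. The argument combines the use of small Dirichlet forms from \cite{GPV} with the Faber--Krahn method of \cite{Grig}. The passage to the limit follows the barrier approach of \cite{BS}, and our comparison proof adapts ideas of \cite{CS,Kim}.

\medskip\noindent\textbf{Outline:} Section \ref{main} introduces the model and states the results. Section \ref{disc} discusses their scope, and Section \ref{proofs} contains the proofs.

\section{Main results}\label{main}

\subsection{Motivation}
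Let $d\in\{2,3\}$, $x=(x',x_d)$ and $\Gamma=\{x_d=0\}$. For $q\in\R$ and $x_d\ge0$ define $\xi,\eta\ge0$ by $\xi+i\eta=\sqrt{q+ix_d}$. For a unit vector $e$ parallel to $\Gamma$ put
\[
\eta_e(x):=\eta(x\cdot e,x_d).
\]
In polar coordinates about the front this is $\sqrt r\sin\frac\theta2$. The field $K\eta_e$ vanishes on the bonded part $\{x\cdot e\geq0\}$ of $\Gamma$ and is traction-free on the crack $\{x\cdot e<0\}$. Its energy release rate is $\pi K^2/8$. If breaking the plane costs $\gamma$ per unit area, Griffith's criterion is therefore $K=\sqrt{8\gamma/\pi}$.

\subsection{Discrete kinematics and dynamics}
Consider scalar displacements of $\Z^d$. Nearest-neighbour bonds crossing $\{x_d=-\frac12\}$ have a potential $\phi$, and all others have the potential $r^2/2$. Take the sum and the difference of the displacements at mirror sites, each divided by $\sqrt2$. These decouple, in both the energy and the Langevin dynamics, and the sum is Gaussian. We study the difference $u$. It is defined on $\Lambda=\Z^d\cap\{x_d\ge0\}$ and has energy
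\begin{equation}\label{energy}
\tfrac12\|\nabla u\|^2+\sum_{x\in\Gamma}\psi(u_x),\qquad \psi(r):=\phi(\sqrt2r),
\end{equation}
where $\|\nabla u\|^2$ is the sum of squared differences over the bonds of $\Lambda$.

\begin{assumption}
The potential $\psi\in C^2(\R)$ is even and nondecreasing on $[0,\infty)$, with $\psi(0)=0$. It equals a constant $\psi_\infty>0$ on some interval $[R,\infty)$.
\end{assumption}

Fix $T>0$. With $\Delta$ the graph Laplacian of $\Lambda$ and independent Brownian motions $B_x$, the dynamics is
\begin{equation}\label{sde}
du_x=\big(\Delta u_x-\mathbf 1_\Gamma(x)\psi'(u_x)\big)\,dt+\sqrt{2T}\,dB_x .
\end{equation}
Bonds can both break and heal. We consider two ways of loading the crystal.
\begin{itemize}
\item[(S)] \emph{A slab.} The macroscopic domain is $(\R/\Z)^{d-1}\times[0,1]$. The data are continuous functions $U_0(x)\ge0$ and $U_1(x',t)>0$ that agree at $x_d=1$, $t=0$. The lattice has period $N$, and $u=\sqrt N\,U_1(x'/N,t/N^2)$ at $x_d=N$.
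\item[(K)] \emph{A crack-tip field.} Here $d=2$, the macroscopic domain is the half-plane, and $U_0=K\eta_{e_1}$ with $K>0$. We set $u=K\eta_{e_1}$ for $|x|_\infty\ge N^2$.
\end{itemize}
In both cases the load is applied to a crystal in thermal equilibrium:
\[
u(x,0)=\sqrt N\,U_0(x/N)+\omega_x .
\]
The field $\omega$ is independent of $B$, and its law is the Gibbs measure of \eqref{energy} at temperature $T$ with zero boundary values. The initially bonded set $P_0$ consists of the points of $\Gamma$ near which $U_0\le Cx_d$ for some $C$. The rescaled displacement is
\[
u^N(x,t):=N^{-1/2}u(\lfloor Nx\rfloor,N^2t).
\]

\subsection{Analysis of the model}
The \emph{free field} on a finite set of sites has density proportional to $\exp(-\|\nabla\vp\|^2/2T)$ and vanishes at all other sites. Put $Y:=(\psi_\infty-\psi)/T\geq0$. For the free field on $Q_k=\{0,\dots,k-1\}^d$ let
\[
Z_k:=\E\exp\sum_{x\in\Gamma\cap Q_k}Y(\vp_x).
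\]
This is the ratio of the partition functions of the intact and the cleaved cube.

\begin{prop}[Surface free energy]\label{gamma}
The limit $\gamma:=\lim_{k\to\infty}Tk^{1-d}\log Z_k$ exists. It satisfies $0<\gamma\le\psi_\infty$ and $\gamma\ge\psi_\infty-CT$, with $C$ independent of $T$.
\end{prop}

We set
\[
K_T:=\sqrt{8\gamma/\pi}.
\]
The limit problem is the heat equation, with zero traction on the crack, zero displacement on the rest of $\Gamma$, and SIF equal to $K_T$ on the front. Since fronts can merge or become singular, we formulate it in the viscosity sense.

Macroscopic functions are reflected evenly in $\Gamma$, so that ``caloric'' includes the Neumann condition. Given $z_0=(x_0,t_0)\in\Gamma\times(0,\infty)$, let $U_r(x,t)=r^{-1/2}U(x_0+rx,t_0+r^2t)$, and define blow-ups $P_r$ of sets likewise. We write $U\preceq f$ at $z_0$ if $(U_r-f)_+\to0$ as $r\to0$, uniformly on bounded subsets of $\{t<0\}$. The relation $\succeq$ is defined in the same way.

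\begin{definition}
A \emph{subsolution} is an upper semicontinuous subcaloric function $U\ge0$, together with a relatively open set $P\subset\Gamma\times[0,\infty)$ on which $U=0$, such that:
\begin{itemize}
\item[(G1)] If $U\preceq a\eta_e$ at $z_0$ with $a<K_T$, and every compact subset of $\{x_d=0,\ x\cdot e>0,\ t<0\}$ lies in $P_r$ for small $r$, then $z_0\in P$.
\end{itemize}
A \emph{supersolution} is a locally bounded, lower semicontinuous function $V\ge0$, supercaloric off $Z:=\{x_d=0,\ V=0\}$, such that:
\begin{itemize}
\item[(G2)] If $V\succeq b\eta_e$ at $z_0$ with $b>K_T$, then $V(z_0)>0$.
\item[(G3)] For some $C_0$ and all small $r$: if $x_0\in\Gamma$ and $V(\cdot,t_0)\ge C_0\sqrt r$ on $B(x_0,2r)$, then $V(x_0,t)>0$ for $0\le t-t_0\le r^2/C_0$.
\end{itemize}
A \emph{Griffith evolution} with data $(U_0,U_1)$ is a caloric function in $\{0<x_d<1\}$ that agrees there with both a subsolution and a supersolution, where $U\le U_0\le V$ at $t=0$, $U\le U_1\le V$ at $x_d=1$, and $P\supset P_0\times\{0\}$.
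\end{definition}

Suppose a smooth front separates $P$ from $\{V>0\}$ and the displacement has the usual expansion $K\eta_e+o(\sqrt r)$. Then (G1) and (G2) say that $K=K_T$, whether the front advances, rests or recedes. Condition (G3) says that an open crack cannot close instantly.

We call data \emph{strictly ordered}, $(U_0,U_1)\prec(U_0',U_1')$, if $U_0\le U_0'$, $U_1<U_1'$ and $\Gamma\cap\{U_0'=0\}\subset P_0$.

\begin{theorem}[Comparison]\label{comp}
Griffith evolutions with strictly ordered data are ordered. In a strictly increasing one-parameter family of data, all but countably many members have at most one Griffith evolution.
\end{theorem}

\subsection{The scaling limit}
The following are our main results. They hold for every $T>0$ and for any coupling of the systems with different $N$.

\begin{theorem}[Griffith's criterion]\label{limit}
In setting \textup{(S)}, almost surely, $(u^N)$ is precompact for locally uniform convergence in $\{0<x_d<1\}\times[0,\infty)$, and every limit point is a Griffith evolution with data $(U_0,U_1)$. In particular, $u^N$ converges to a deterministic limit for all but countably many members of any strictly increasing family of data.
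\end{theorem}

\begin{theorem}[Absence of lattice trapping]\label{tip}
There is a nondecreasing function $X:(0,\infty)\to\R$ with
\[
\operatorname{sign}X(K)=\operatorname{sign}(K-K_T)
\]
for which the following holds almost surely in setting \textup{(K)}. On each compact subset of $\{x_2=0,\ x_1<X(K)\sqrt t\}$ we have $u^N\ge c>0$ for large $N$. On each compact subset of $\{x_2=0,\ x_1>X(K)\sqrt t\}$ we have $|u^N|\le N^{-1/2}\log^5N$ for large $N$. In $\{x_2>0\}$, $u^N$ converges locally uniformly to the solution of the heat equation with initial value $K\eta_{e_1}$, zero traction on the first set and zero displacement on the second.
\end{theorem}

\section{Conclusion and discussion}\label{disc}

\subsection{Temperature and lattice trapping}
The model can trap cracks very strongly at $T=0$. In setting (K), let $w$ equal $\eta_{e_1}$ on the outer boundary, vanish on $\Gamma\cap\{x_1\ge0\}$, and be discrete harmonic elsewhere. The standard estimates for a random walk avoiding a half-line \cite{LL} give $w\ge c$ on the crack and $0\le\Delta w\le C$, uniformly in $N$. Thus $Kw$ is a stationary subsolution if $cK\ge R$, and $Kw+r_0$ is a supersolution if $\psi'(r_0)\ge CK$. Since $\max\psi'\ge\psi_\infty/R$, there is an equilibrium with its tip at the origin whenever $R/c\le K\le\psi_\infty/(CR)$. For a narrow well this interval is as wide as one likes. Theorem \ref{tip} shows that any positive temperature reduces it, macroscopically, to a point.

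The SIF of \cite{BHO20} is $k=K/\sqrt2$. By Proposition \ref{gamma}, our threshold for $k$ tends to $2\sqrt{\psi_\infty/\pi}$ as $T\to0$. For the bond energy $1/6$ used there this is about $0.4607$, which lies between the fold loads found in \cite{BHO20,Qian}.

\subsection{The role of the energy barriers}
A macroscopic front takes a time of order $N$ to cross one lattice cell, whereas our proof shows that it responds to its load within a time $N^{o(1)}$. This is why the barriers do not appear in the limit. We expect them to reappear when $T$ is of order $1/\log N$. We do not treat that regime, and we obtain neither Arrhenius rates nor a rate of convergence.

\subsection{Other crack models}
Unlike \cite{BHO20}, we allow bonds to break only on one plane. Some restriction is needed at positive temperature: if every bond has bounded energy, a single atom can escape at finite cost and there is no Gibbs measure. Our proofs also use the harmonic bulk and the maximum principle. Anharmonic crystals, vectorial displacements and inertia are not covered.

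\section{Proofs}\label{proofs}

\subsection{Preliminaries}
The scales $\lambda,\ell,L,N$ are large integers, and constants do not depend on them. We also use \eqref{sde} with other potentials $\psi_x$ on $\Gamma$, and call $-\psi_x'$ the \emph{force}. One of these is $\psi_-(r):=\psi(\min(r,0))$, whose force is nonnegative and dominates that of $\psi$. Solutions with the same noise, ordered data and ordered forces remain ordered. Hence Gibbs measures increase stochastically with the boundary values and the forces.

\subsubsection*{Linear estimates}
Reflection turns $\Delta$ into the Laplacian of $\Z^d$, so the usual random walk estimates apply \cite{LL}. The heat kernel satisfies
\begin{equation}\label{hk}
p_t(x,y)\le C(1+t)^{-d/2}\exp\big(-|x-y|/\sqrt{1+t}\big),
\end{equation}
and on $\Lambda$ each spatial difference gains a factor $(1+t)^{-1/2}$. On the clamped domains of diameter $O(\lambda)$ used below, \eqref{hk} holds with an extra factor $\ee^{-ct/\lambda^2}$, and $G=(-\Delta)^{-1}$ has $G(x,x)\le C\log\lambda$.

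Let $z$ be the solution of \eqref{sde} with zero force and zero data. On such a domain, $|z|\le\zeta$ up to time $t\geq1$ except with probability
\begin{equation}\label{noise}
(\lambda t)^C\exp(-c\zeta^2/\log\lambda).
\end{equation}
The function $u-z$ solves the heat equation with the force as its source. Statements about all times in an interval will be checked on a grid of mesh $\lambda^{-C}$. Between grid points our polynomially bounded processes move by less than $1$, outside an event of probability $\ee^{-\lambda}$, and this is absorbed in the constants.

A \emph{disc} $D=D(c,\rho)$ is a closed ball of $\Gamma$, and its \emph{edge} is its relative boundary. We put $D^{j}=D(c,\rho+j)$. A \emph{moving disc} has $|\dot c|+|\dot\rho|\le1/\rho$. A \emph{residual} is a function bounded by
\[
C(1+r)^{-7/2}+C\mathbf 1_\Gamma(1+r)^{-3/2},
\]
where $r$ is the distance to the edge of a moving disc. Our barriers have $k$th derivatives of order $r^{1/2-k}$, so their discretisation errors are residuals by Taylor's theorem. The sum of a residual over a ball of radius $r\geq 1$ is $O(r^{d-2})$. By \eqref{hk}, its heat potential up to time $t$ is $O(\log t)$, and is $O(\log\lambda)$ on a clamped domain. We always choose $\zeta$ larger than such potentials and than $R+1$.

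\subsubsection*{Gaussian inequalities}
Let $\vp$ be a free field and $F(\vp)=\exp\sum_{x\in A}Y(\vp_x)$. Then $F$ is a mixture of indicators of symmetric convex sets. Anderson's inequality \cite{And} says that translation does not increase the centred Gaussian measure of such a set. This gives the upper bound in
\begin{equation}\label{and}
\ee^{-\|\nabla m\|^2/2T}\,\E F(\vp)\le\E F(\vp+m)\le\E F(\vp),
\end{equation}
where $m$ is supported on the free sites. The lower bound follows from a change of variables and symmetry. Consequently
\begin{equation}\label{subg}
\E\big[F\ee^{\mathfrak l}\big]\le\E F\;\E \ee^{\mathfrak l}\qquad\text{for every linear functional }\mathfrak l .
\end{equation}
In particular $\omega_x$ is sub-Gaussian with variance $O(\log N)$.

We use three further facts \cite{BGL}. If $\mu_0\propto \ee^{-H/T}$ and $\operatorname{Hess}H\ge-\Delta$, then
\begin{equation}\label{lsi}
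\Ent(\nu|\mu_0)\le\frac T2\int\Big\langle\nabla\log\frac{d\nu}{d\mu_0},G\nabla\log\frac{d\nu}{d\mu_0}\Big\rangle\,d\nu .
\end{equation}
Under $\mu_0$ the functional $\langle p,v\rangle$ is sub-Gaussian about its mean, with variance $T\langle p,Gp\rangle$. Finally, adding a bounded function to $H/T$ multiplies the Poincar\'e constant by at most the exponential of its oscillation.

\subsubsection*{Bonded discs}
For $D=D(c,\rho)$ define the spheroidal coordinate $s=s_D(x)$ by
\[
\frac{|x'-c|^2}{1+s^2}+\frac{x_d^2}{s^2}=\rho^2,\qquad\text{and put}\qquad\eta_D=\sqrt{\rho/2}\,s,\quad E^h_D=\{\eta_D\le h\sqrt\rho\}.
\]
For the unit disc and $s\le1$, direct calculation gives
\begin{equation}\label{sph}
\Delta F(s)=|\nabla s|^2\Big(F''+\frac{(d-1)s}{1+s^2}F'\Big),\quad|\nabla s|\ge1,\quad|\nabla's|+|x\cdot\nabla s|\le2s|\nabla s|^2 .
\end{equation}
The support function of $\{\eta_D\le k\}$ in a unit direction $\vartheta$ is $c\cdot\vartheta'+(\rho^2|\vartheta'|^2+2k^2\rho)^{1/2}$. Its $\rho$-derivative is at least $|\vartheta'|$. Hence
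\begin{equation}\label{mono}
D\subset D'\implies\eta_{D'}\le\eta_D,\qquad D\subset\{x\cdot e\ge0\}\implies\eta_e\le\eta_D .
\end{equation}
By H\"older continuity, $\eta_D\le\eta_{D^5}+C$ on $E_D^1$.

\subsubsection*{Cracked discs}
Put $\xi^D+i\eta^D=(|x'-c|-\rho+ix_d)^{1/2}$ and $\Tu^h_D=\{\xi^D,\eta^D<h\sqrt\rho\}$, which is a thin tube around the edge. Fix a smooth $\chi$ that vanishes on $[0,\frac14]$, increases strictly afterwards, and has $|\chi'|,|\chi''|\le1$. Define
\[
\Psi^b_D:=b\Big(\eta^D+\frac{(\eta^D)^2}{\sqrt\rho}-h^2\sqrt\rho\,\chi\Big(\frac{\xi^D}{h\sqrt\rho}\Big)\Big).
\]
In a meridian plane the Laplacian is $(\partial_\xi^2+\partial_\eta^2)/4r$, which contributes at least $b/(4r\sqrt\rho)$. On $\Tu_D^{2h}$, the curvature and motion of the disc contribute $O(bh/(r\sqrt\rho))$. Thus, for small $h$, $\Psi^b_D$ is subcaloric in $\Tu^{2h}_D$ off $\Gamma\setminus D$. On $\Gamma\setminus D$ it is nonpositive and has positive normal derivative.

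Given $b_1<b$ and a small $h$, all sufficiently small $\delta>0$ have the following property:
\begin{equation}\label{protrude}
D\subset\{x\cdot e\le\delta\rho\}\implies\Psi_D^{b_1}\le b\eta_e-\delta\sqrt\rho\quad\text{on }\Tu_D^{2h}\setminus\Tu_D^{h/2}.
\end{equation}
Indeed $\eta_e\ge\eta^D-\sqrt{\delta\rho}$, while $b\eta^D-\Psi_D^{b_1}\ge ch^2\sqrt\rho$ on this set.

The constant $\pi/8$ enters through the next lemma, which expresses the known minimality of the half-plane solution.

\begin{lemma}\label{cal}
Let $w\in H^1(\R^2_+)$ have bounded support, and let $I=\{x_1>0:w(x_1,0)\ne0\}$. Then
\[
\int_0^\infty\frac{|w(x_1,0)|}{2\sqrt{x_1}}\,dx_1\le\frac{\sqrt\pi}2|I|^{1/2}\|\nabla w\|.
\]
If $|I|=0$, then $\frac{\pi b^2}8\big|\{x_1<0:|w(x_1,0)|\ge b\sqrt{|x_1|}\}\big|\le\frac12\|\nabla w\|^2$ for all $b>0$.
\end{lemma}
\begin{proof}
Let $\Phi=b\eta_{e_1}$. Its horizontal translates foliate $\{x_2>0,U>0\}$. Let $p(x_2,U)=b(-\eta,\xi)/2r$ be the gradient of the leaf through a given point. The function $\Theta(x_2,U)=\frac{b^2}4\arctan\frac{2U^2}{b^2x_2}$ satisfies $\partial_U\Theta=p_2$ and $\partial_{x_2}\Theta=-\frac12|p|^2$. So for any function $U\ge0$,
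\[
\tfrac12|\nabla U|^2\ge p\cdot\nabla U-\tfrac12|p|^2=\partial_1\int_0^Up_1+\partial_2\big[\Theta(x_2,U)\big],
\]
with equality for $U=\Phi$. Suppose $U-\Phi\in H^1$ has bounded support. Integrate over $\{x_2>t\}$ and let $t\to0$. Since $U(x_1,t)^2=o(t)$ at almost every zero of the trace, we obtain
\[
\frac12\int\big(|\nabla U|^2-|\nabla\Phi|^2\big)\ge\frac{\pi b^2}8\int_\Gamma\big(\mathbf 1_{\Phi>0}-\mathbf 1_{U>0}\big).
\]
For the first claim take $U=\Phi+|w|$ and optimise over $b$. For the second take $U=(\Phi-|w|)_+$.
\end{proof}

\subsection{Proofs about the equilibrium measure}

\begin{proof}[Proof of Proposition \ref{gamma}]
Place translates of $Q_k$ along $\Gamma$, separated by corridors of width one, and condition on the field outside them. By the Markov property and \eqref{and}, each contributes a factor of at most $Z_k$. Thus $\limsup_m m^{1-d}\log Z_m\le k^{1-d}\log Z_k+C/k$, and the limit exists. Clearly $\gamma\le\psi_\infty$.

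For positivity we expand in pinned sites, as in \cite{BV}. Divide $\Gamma\cap Q_k$ into blocks of side $j$, and let $A$ contain one site from each. In lexicographic order, each conditional variance of $\vp|_A$ is at most $CTj$. The precision matrix of $\vp|_A$ is at most $4d/T$. Hence
\[
\mathbb P(|\vp|\le r\text{ on }A)\ge\big(cr(Tj)^{-1/2}\ee^{-2dr^2/T}\big)^{|A|}.
\]
Expand $\prod_x(1+(\ee^{Y(\vp_x)}-1))$ and keep only these sets $A$, with $r$ small and fixed. Each block contributes a factor of at least $c(T)j^{d-3/2}$, which exceeds $1$ for large $j$. Finally, the displayed bound with $j=1$ and $r=\sqrt T$ gives $\gamma\ge\psi_\infty-CT$.
\end{proof}

We need a large deviation bound of the type proved for bulk pinning in \cite{FuSa}. Let $\mathcal D$ be the closure of a tube or of a periodic slab. Let $\Gamma_0\subset\Gamma\cap\mathcal D$ be closed, and let $W\subset\Gamma_0$ be a disc, an annulus or empty. Let $\vp$ be the free field on the sites of $\lambda\mathcal D$, with those of $\Gamma\setminus\lambda\Gamma_0$ removed. Put $n=\lambda^{d-1}$, and regard $\hat\vp=\lambda^{-1/2}\vp(\lfloor\lambda\,\cdot\rfloor)$, with its values on $\Gamma$, as an element of $\mathcal X=L^2\times L^3(\Gamma)$. Let $\mathcal H\subset\mathcal X$ consist of the $H^1$ functions that vanish outside $\mathcal D$ and on $\Gamma\setminus\Gamma_0$.

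\begin{lemma}\label{ldp}
Suppose that $\hat m_\lambda\to m$ uniformly on $W$. Suppose that $f_\lambda$ is a residual plus a function $\sigma_\lambda$ on $\Gamma$ with $\sqrt\lambda\,\sigma_\lambda(\lambda\,\cdot)\to\sigma$ in $L^{3/2}$. Then for closed $\mathcal F\subset\mathcal X$,
\begin{multline*}
\limsup\frac Tn\log\E\Big[\exp\Big(\sum_{\lambda W}Y(m_\lambda+\vp)+\frac{\langle f_\lambda,\vp\rangle}T\Big);\ \hat\vp\in\mathcal F\Big]\\
\le\sup_{w\in\mathcal F\cap\mathcal H}\Big(\gamma|W\cap\{m+w=0\}|+\int_\Gamma\sigma w-\frac12\|\nabla w\|^2\Big).
\end{multline*}
Moreover $T\log\E\exp\sum_{\lambda W}Y(\vp)\ge\gamma|W|n-o(n)$.
\end{lemma}
\begin{proof}
Consider the $\mathcal X$-distance from $\hat\vp$ to its averages over cubes of side $\delta$. It has mean $o(1)$. By the Poincar\'e and trace inequalities it is $C\delta^{1/6}n^{-1/2}$-Lipschitz with respect to $\|\nabla\vp\|$. Gaussian concentration shows that $\hat\vp$ is exponentially tight at speed $n$, and that its norm has Gaussian tails. The pairing of $\vp$ with the residual has variance $O(\lambda^{d-2}\log\lambda)=o(n)$, so it does not affect the rate. It therefore suffices to treat a small ball about any $w\in\mathcal X$.

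Let $O$ be a finite union of cubes in the interior of $W$ that differs from $W\cap\{m+w=0\}$ by measure less than $\eps$. If the ball is small, at most $2\eps n$ sites outside $\lambda O$ contribute to the sum. For a smooth vector field $\vartheta$ let $\mathfrak l=\lambda^{-1/2}\sum\vartheta(x/\lambda)\cdot\nabla\vp$. Its variance is at most $Tn(\int|\vartheta|^2+o(1))$. Summation by parts shows that $\mathfrak l/n$ is, on the ball, within $\eps$ of the weak pairing $\int\vartheta\cdot\nabla w$, boundary term included. The conditioning argument above gives $T\log\E\exp\sum_{\lambda O}Y(\vp)\le\gamma|O|n+o(n)$. By Chebyshev's inequality, a Gaussian shift and \eqref{and}, the rate of the ball is at most
\[
\gamma|O|+\int_\Gamma\sigma w-\int\vartheta\cdot\nabla w+\frac12\int|\vartheta|^2+C\eps .
\]
Optimising over $\vartheta$ proves the upper bound.

For the lower bound, almost fill $\lambda W$ with the bases of separated cubes of side $k\approx\delta\lambda$. Condition on their exterior, and let $\mathfrak h$ be the harmonic extension into one cube. Let $\chi_0$ be a cutoff in this cube, equal to $1$ at distance $\lambda^{3/4}$ from its clamped faces. Then
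\[
\E\|\nabla(\chi_0\mathfrak h)\|^2=\sum_{xy}\E[\mathfrak h_x\mathfrak h_y]\big(\chi_0(x)-\chi_0(y)\big)^2=o(n).
\]
Replacing $\mathfrak h$ by $\chi_0\mathfrak h$ changes $o(n)$ terms of the sum. By \eqref{and} and Jensen's inequality, each cube contributes at least $Z_k\ee^{-o(n)}$. Let $\delta\to0$.
\end{proof}

\subsubsection*{The bonded cell}
Fix $0<a<a_1<K_T$ and a small $h$. For a site $y\in\Gamma$ let $D=D(y,\lambda)$ and $E=E^h_D$. Choose a smooth nondecreasing $g$, with $g(s)\le s$, that equals $\int_0^s(1+r^2)^{(1-d)/2}dr$ for $s\le3h$ and is constant for $s\ge4h$. Put
\[
\Phi=a_1\sqrt{\lambda/2}\,g(s_D).
\]
For small $h$ there is $a'>a$ such that $\Phi\ge a'h\sqrt\lambda$ outside $E$ and on the \emph{boundary of $E$}, by which we mean its sites with a neighbour outside $E$. Let $f$ be minus the continuum Laplacian of $\Phi$ off $D$. By \eqref{sph}, $f$ is smooth and vanishes on $E_D^{2h}$.

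The cell is the slab $(\Z/4\lambda\Z)^{d-1}\times\{0\le x_d<5h\lambda\}$, clamped at the top to the constant value of $\Phi$, with energy
\[
H_y(v)=\tfrac12\|\nabla v\|^2-\langle f,v\rangle+\sum_D\psi(v_x)+\sum_{\Gamma\setminus D}\psi_-(v_x).
\]
Let $\mu_y$ be its Gibbs measure, and write $\vp=v-\Phi$. The equation for $\vp$ has the source $f+\Delta\Phi$. This is a residual plus $\sigma_\lambda=\mathbf 1_D\Phi(\cdot+e_d)$, and the rescaled limit of $\sigma_\lambda$ is $\sigma=a_1(2-2|x'|^2)^{-1/2}$ on the unit disc $W$.

The force is nonnegative where $\vp\le0$ and nonpositive where $\vp\ge0$. Also $0\le \ee^{t\Delta}\sigma_\lambda\le C(1+t)^{-3/4}$. When $|z|\le\zeta$, the maximum principle gives, for $t>t'$,
\begin{equation}\label{path}
-\ee^{(t-t')\Delta}\vp_-(t')-C\zeta\le\vp(t)\le \ee^{(t-t')\Delta}\vp_+(t')+C(t-t')^{1/4}+C\zeta .
\end{equation}
If $t-t'\approx\theta\lambda^2$, the right side is at most $C(\theta^{-d/4}\|\hat\vp(t')\|+\theta^{1/4})\sqrt\lambda+C\zeta$. If $t-t'\ge\lambda^3$, polynomially bounded initial values have decayed. Thus, given $\tau>0$, there is $\tau_1>0$ with the following property. If $\zeta\le\lambda^{1/5}$ and $\|\hat\vp\|\le\tau_1$ at integer times, then from time $\lambda^3$ on
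\begin{equation}\label{reg}
-\lambda^{1/4}\le-C\zeta\le\vp\le\tau\sqrt\lambda .
\end{equation}

\begin{lemma}\label{statb}
Let $h$ be small and $\tau>0$.
\begin{itemize}
\item[(i)] $\mu_y(\|\hat\vp\|\ge\tau)\le \ee^{-c(\tau)n}$.
\item[(ii)] With $\mu_y$-probability at least $1-\ee^{-cn}$, at least $cn$ sites of $D$ have $|v_x|\le R$.
\item[(iii)] Consider a Gibbs measure on $E$ with potential $\psi$ on $D$, potential $\psi$ or $\psi_-$ at each other site of $\Gamma$, and boundary values at most $ah\sqrt\lambda+1$. Then $\max_Du\le\tau\sqrt\lambda$ with probability at least $1-\exp(-\lambda^{1/3})$.
\end{itemize}
\end{lemma}
\begin{proof}
For $w\in\mathcal H$ let $I=W\cap\{w\ne0\}$. Since the slab is thin, $\|w\|_{L^2}\le5h\|\nabla w\|$ and $\|w\|^2_{L^2(\Gamma)}\le5h\|\nabla w\|^2$. Split $w$ with a cutoff at distance $\kappa$ from the edge. Apply Lemma \ref{cal} in meridian planes to the part near the edge, and the trace bound to the rest. This gives
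\[
\int_W\sigma|w|\le\Big[(1+C\kappa)\Big(1+\frac{Ch}\kappa\Big)\frac{a_1\sqrt\pi}2+C\sqrt{\frac h\kappa}\Big]|I|^{1/2}\|\nabla w\|.
\]
Now $a_1\sqrt\pi/2<\sqrt{2\gamma}$. Choosing $\kappa$ and then $h$ small, we obtain
\begin{equation}\label{coer}
\int_W\sigma|w|\le(1-c)\big(\gamma|I|+\tfrac12\|\nabla w\|^2\big).
\end{equation}

Relative to the free field, the partition function of the cell is at least $\exp(\gamma|W|n/T-o(n))$. To see this, use Lemma \ref{ldp} and Jensen's inequality under the symmetric measure with weight $\exp\sum_DY(\vp)$. The linear term has mean zero, and the terms $\psi_-(\Phi+\vp)$ have total mean $o(n)$ by \eqref{subg}. For upper bounds we drop $\psi_-\geq0$. Then (i) follows from Lemma \ref{ldp} and \eqref{coer}.

If fewer than $c'n$ sites have $|v_x|\le R$, then $\sum_DY\le Cc'n$. Also $\int\sigma w-\frac12\|\nabla w\|^2\le(1-c)\gamma|W|$ by \eqref{coer}. Lemma \ref{ldp} with the empty set in place of $W$ now proves (ii).

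For (iii), run the cell dynamics from $\mu_y$ with $\zeta=\lambda^{1/5}$. By (i) and \eqref{noise}, \eqref{reg} holds under $\mu_y$ with the required probability. Its lower bound shows that $v$ exceeds the given boundary values, so (iii) follows by monotonicity.
\end{proof}

\begin{lemma}\label{stato}
For $b>K_T$ there is $\eps>0$ with the following property. For large $\lambda$ and each $e$ there is a set of sites $A\subset B(0,3\lambda-1)$, containing $0$, such that under the Gibbs measure on $A$ with any boundary values at least $b\eta_e-2\eps\sqrt\lambda$, we have $u_0\ge2\eps\sqrt\lambda$ with probability at least $1-\exp(-\lambda^{1/3})$.
\end{lemma}
\begin{proof}
The choice of $\eps$ below is independent of $e$. After decreasing it, we therefore need only finitely many directions, and we fix one. Choose $K_T<b_1<b$, and $h,\delta$ as in \eqref{protrude}. Let $D=D(-(1-\delta)\lambda e,\lambda)$, and let $A$ consist of the sites of $\Tu_D^h$ not in $\Gamma\setminus D$. Subtracting the potential of a residual from $\Psi_D^{b_1}-2\eps\sqrt\lambda$ gives a discrete subharmonic function $m_\lambda$ below the boundary values. By monotonicity we may assume that $u=m_\lambda+\vp$, where $\vp$ is the free field weighted by $\exp\sum Y(m_\lambda+\vp)\ge1$.

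Let $\Psi$ be the rescaled barrier and $W$ the part of the rescaled disc in the tube. For $w\in\mathcal H$, Lemma \ref{cal} in meridian planes gives
\[
\gamma|W\cap\{\Psi-2\eps+w=0\}|\le C\eps+\gamma|W\cap\{|w|\ge(1-2\sqrt\eps)\Psi\}|\le C\eps+\tfrac12(1-c)\|\nabla w\|^2,
\]
provided $h$ and $\eps$ are small. By Lemma \ref{ldp}, for any $\tau>0$ and all small $\eps$, we have $\|\hat\vp\|\le\tau$ except with probability $\ee^{-cn}$.

It remains to estimate $\vp_0$. For $r\le\delta'\lambda$ with $\delta'\ll\delta$, let $M_r$ be the value at $0$ of the harmonic extension of $\vp$ from $\{|x|_\infty\ge r\}$. Condition on this exterior, and let $\lfloor r/2\rfloor\le r'<r$. Under the free field, $M_{r'}-M_r$ is a centred Gaussian of variance at most $Cr^{2-d}$. The weight changes conditional probabilities by a factor of at most $\exp(Cr^{d-1})$. Hence $|M_{r'}-M_r|\le C\sqrt r+\lambda^{1/4}$ except with probability $2\ee^{-c\sqrt\lambda}$. Summing dyadically gives $|\vp_0-M_r|\le C\sqrt{\delta'\lambda}$.

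Average this over $r\in[\delta'\lambda/2,\delta'\lambda]$. Harmonic measure is at most $Cr^{1-d}$ per site, so $|\vp_0|\le C(\sqrt{\delta'}+\delta'^{-d/2}\tau)\sqrt\lambda$. Since $m_\lambda(0)\ge(b_1\sqrt\delta-3\eps)\sqrt\lambda$, it suffices to choose $\delta'$, $\tau$ and $\eps$ small, in this order.
\end{proof}

\subsection{Barrier estimates}
The next two lemmas are deterministic. They turn information at a scale $\lambda$ into information at larger scales, and each will be used at two levels. We assume that $u$ solves \eqref{sde} in the region concerned, possibly with other potentials, and that $|z|\le\zeta$.

Divide time into steps $[jt_\lambda,(j+1)t_\lambda]$. Given parameters $a,h$, a site $y\in\Gamma$ has \emph{low load} at time $t$ if $u(\cdot,t)\le ah\sqrt\lambda$ on $E^h_{D(y,\lambda)}$. Certain pairs $(y,j)$ are declared \emph{ready}. A ready pair is \emph{bonded} if $y$ has low load throughout step $j$. In that case every $(y',j+1)$ with $|y'-y|_\infty\le1$ is also ready. We say that $u$ has the \emph{bonding property} with tolerance $\tau$ if
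\[
u(\cdot,t)\le\tau\sqrt\lambda\quad\text{on }D(y,\lambda)
\]
whenever $(y,j)$ is ready, $t$ lies in step $j$, and $y$ has low load during $[jt_\lambda,t]$.

For a moving disc let $\mathcal Y_j$ be the set of sites in $D(jt_\lambda)^{4-\lambda}$. Only the pairs $(y,j)$ with $y\in\mathcal Y_j$ enter the following lemma.

\begin{lemma}\label{upper}
Let $0<a_0<a_1$, let $h_1$ be small in terms of these, and let $M$ be large. Suppose that forces are nonpositive where $u\ge0$, and that $u$ has the bonding property with $h\le h_1$, $M\zeta\le\tau\sqrt\lambda$ and $3\tau\le(a-a_1)h$. From the start $t_1$ of some step, let $D(t)$ be a moving disc with $\rho\ge M\max(\lambda,t_\lambda)$, such that
\begin{equation}\label{load}
u\le a_0h_1\sqrt\rho\quad\text{on }E^{h_1}_{D(t)}.
\end{equation}
Assume one of the following.
\begin{itemize}
\item[(i)] The pairs of the first step are ready, and $u(t_1)\le a_0\eta_D+\zeta$ on $E_D^{h_1}$.
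\item[(ii)] During $[t_1,t_1+\rho^2]$ the disc rests and the pairs are bonded.
\end{itemize}
Then all the pairs are bonded. Moreover $u\le a_1\eta_D+2\tau\sqrt\lambda$ on $E_D^{h_1}$, after the resting period in case \textup{(ii)}.
\end{lemma}
\begin{proof}
Let $\bar\Phi=a_1\eta_D(1-s_D)$. In case (ii) add $a_1\sqrt{\rho/2}\,(\frac12-(t-t_1)/\rho^2)_+$, with $\rho$ the initial radius. By \eqref{sph}, $\bar\Phi$ is strictly supercaloric on $E_D^{h_1}\setminus D$. Let $q\geq0$ be the potential of a residual dominating its discretisation error. We claim that
\[
u-z<\bar\Phi+q+\tau\sqrt\lambda+2\zeta\quad\text{on }E_D^{h_1}.
\]
This holds initially, and on the boundary by \eqref{load}.

The disc moves by at most $1/M$ in a step. Hence the discs $D(y,\lambda)$, $y\in\mathcal Y_j$, cover $D(t)^2$ and lie in $D(t)^5$ during step $j$. Also, each site of $\mathcal Y_{j+1}$ is within sup-distance $1$ of $\mathcal Y_j$. While the claim holds and the added term vanishes, \eqref{mono} gives, for $y\in\mathcal Y_j$,
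\[
u\le a_1\eta_{D(y,\lambda)}+C+2\tau\sqrt\lambda\le ah\sqrt\lambda\quad\text{on }E^h_{D(y,\lambda)}.
\]
By induction the pairs remain ready, and $u\le\tau\sqrt\lambda$ on $D(t)^2$. So a first contact cannot occur there. At any other contact site $u>0$, so $u-z$ is subcaloric, while $\bar\Phi+q$ is strictly supercaloric. This proves the claim.
\end{proof}

We say that $u$ has the \emph{opening property} at $y\in\Gamma$, with parameters $b,\eps$, if for all $e$ and $t\ge t_\lambda$,
\[
u\ge b\eta_e(\cdot-y)-\eps\sqrt\lambda\ \text{ on }B(y,3\lambda)\times[t-t_\lambda,t]\implies u(y,t)\ge\eps\sqrt\lambda .
\]

\begin{lemma}\label{lower}
Let $h$ be small and $M=M(b,\eps,h)$ large. Let $D(t)$ be a moving disc with $\rho\ge M\max(\lambda,t_\lambda)$, and let $\lambda\ge M\zeta^2$. Suppose that forces are nonnegative where $u\le0$ and vanish on $D(t)$ where $u\ge R$. Suppose that the opening property holds within distance $\lambda$ of the edge. Consider a continuously moving region between $\Tu_D^{h/2}$ and $\Tu_D^{3h/2}$. If $u\ge\Psi_D^b-\zeta$ at the sites adjacent to it, and inside it for an initial time $t_\lambda$, then $u\ge\Psi_D^b-5\zeta$ inside it at all times.
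\end{lemma}
\begin{proof}
Let $q\geq0$ be the potential of a residual as before, and consider a first contact $u-z+q=\Psi_D^b-3\zeta$. The maximum principle excludes contact off $\Gamma$. It also excludes contact on $\Gamma$ farther than $C\zeta^2$ from the edge, since there $u\ge R$ inside $D$ and $u<0$ outside. At a remaining site $y$ we have $u(y,t)\le C\zeta<\eps\sqrt\lambda$. But if $e$ is the outer normal of $D$ near $y$, then on $B(y,3\lambda)\times[t-t_\lambda,t]$,
\[
u\ge\Psi_D^b-5\zeta\ge b\eta_e(\cdot-y)-C(\zeta+\lambda/\sqrt\rho).
\]
This contradicts the opening property.
\end{proof}

\subsection{Proofs about the dynamics}
From now on
\[
L=\lceil\log^{10}N\rceil,\qquad\ell=\lceil L^{1/200}\rceil,\qquad t_L=\lceil\exp(2\ell^9)\rceil=N^{o(1)}.
\]
We shall prove the bonding and opening properties of \eqref{sde} at scale $L$.

Let $\mu$ be the Gibbs measure of a cell of size $L$, with Dirichlet form $\mathfrak D(F)=T\int|\nabla F|^2d\mu$. Call a probability measure $\nu=F^2\mu$ \emph{nearly stationary} if $\mathfrak D(F)\le\exp(-\ell^9)$.

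\begin{lemma}\label{restore}
Let $1\le\alpha\le\beta\le L^6$. Suppose that no nearly stationary law with density at most $\ee^{4\beta}$ is carried by a set of $\mu$-measure at most $\ee^{-\alpha}$. Start the dynamics from a measure of mass at most $1$ and density at most $\ee^\beta$. Then at times $t\ge t_L/2$ it is bounded by $\ee^\alpha\mu$ plus a measure of mass $\ee^{-\beta}$.
\end{lemma}
\begin{proof}
Let $\varrho_t\le \ee^\beta$ be the density and $F_t=(\varrho_t-\ee^\alpha)_+$. Then $\mu(F_t>0)\le \ee^{-\alpha}$ and $\frac d{dt}\mu(F_t^2)=-2\mathfrak D(F_t)$. While $\mu(F_t^2)\ge \ee^{-2\beta}$, the law proportional to $F_t^2\mu$ has density at most $\ee^{4\beta}$, so it is not nearly stationary. Hence $\mu(F_t^2)$ decays at rate at least $2\exp(-\ell^9)$. It starts below $\ee^\beta$, so it is below $\ee^{-2\beta}$ by time $2\beta\exp(\ell^9)$.
\end{proof}

For a $\mu$-reversible Markov operator $\Pi$, the Cauchy--Schwarz inequality gives
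\[
\|\nu\Pi-\nu\|_{TV}\le C\langle F,(1-\Pi)F\rangle_\mu^{1/2}.
\]
If $\Pi$ is the semigroup at time $t$, the bracket is at most $t\mathfrak D(F)$. If $\Pi$ resamples a set with at most $C\ell^8$ sites in $\Gamma$, the Poincar\'e inequality bounds it by $CL^2\exp(C\ell^8)\mathfrak D(F)$. A nearly stationary law therefore changes by at most $\ee^{-\ell}$ under such a resampling, and under the dynamics up to time $L^4$.

Now run the dynamics from such a law on $[0,L^4]$. At each grid time we can apply Lemmas \ref{statb}(iii) and \ref{stato} at scale $\ell$, because the conditional laws are nearly Gibbs. A union bound gives the following statement, outside an event of probability $O(L^{-p})$ for every $p$.
\begin{itemize}
\item[($*$)] We may take $\zeta=C\log^2L$. With $t_\ell=1$, the process has the bonding property at scale $\ell$, all pairs being ready, wherever the potentials are as in Lemma \ref{statb}(iii) and there is no body force. It has the opening property at scale $\ell$ wherever the forces within distance $3\ell$ dominate that of $\psi$.
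\end{itemize}

\begin{lemma}\label{fk}
For the bonded cell of size $L$, the hypothesis of Lemma \ref{restore} holds with $\alpha=n/\sqrt\ell$ and $\beta=cn$, where $n=L^{d-1}$ and $c>0$ is small.
\end{lemma}
\begin{proof}
Let $\nu$ be nearly stationary with density at most $\ee^{4\beta}$, and run the dynamics from $\nu$. Choose $a_1<a_2<a_3<a_4<K_T$. We will use Lemma \ref{upper} with the pair $(a_2,a_3)$, some $h_1\le h$, and the property ($*$) with load parameter $a_4$. Given $\tau_0>0$, to be fixed below, choose $c$ small. By Lemma \ref{statb}, with probability $1-O(L^{-p})$ the following hold throughout $[L^3,L^4]$: statement ($*$), the bound \eqref{reg} with $\tau_0$, and $|v|\le R+1$ at $c_1n$ sites of $D$. Here $c_1>0$ does not depend on $\tau_0$.

\smallskip\emph{Step 1: a point where the load is small at all scales.}
The function $w=(v-z-2\zeta)_+$ is subcaloric and $O(\sqrt L)$ on $E_D^{2h}$. Let $\mathfrak m=(\Delta-\partial_t)w\ge0$, restricted to $\mathcal Q=E\times[L^3+L^2,L^3+5L^2]$. Testing with a cutoff shows that $\mathfrak m$ has mass at most $CL^{d+1/2}$. Let $\mathcal P$ be its heat potential on $\Lambda$. Then $w+\mathcal P$ is caloric in $\mathcal Q$, with mean $O(\sqrt L)$.

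Take base points $(x_0,t_0)\in D\times[L^3+2L^2,L^3+3L^2]$, and put $Q_r^+=B(x_0,r)\times[t_0,t_0+r^2]$ for $r\le r_0L$. Interior estimates give
\[
\sup_{Q_r^+}w\le w(x_0,t_0)+\frac{Cr}{\sqrt L}+O_r(x_0,t_0),\qquad O_r:=\sup_{Q_r^+}\big(\mathcal P(x_0,t_0)-\mathcal P\big).
\]
Consider a unit source at a time $t$ before $t_0$. By \eqref{hk}, it contributes at most $Ct^{-1/2}$ to $\sum_{x_0}O_r$ if $t\le r^2$, and at most $Cr/t$ otherwise. Hence the mean of $O_r$ over base points is at most $Cr\log(L/r)/\sqrt L$. The fraction of base points with $O_r>\eps\sqrt r$ for some dyadic $r\le r_0L$ is therefore at most $C\eps^{-1}\sqrt{r_0}\log(1/r_0)$.

On the other hand, $w$ vanishes at a fixed positive fraction of base points. Given $\eps$, we can thus choose $r_0$ small, independently of $\tau_0$, and find a base point with $D(x_0,r_0L)\subset D$ and
\begin{equation}\label{seed}
v\le2\eps\sqrt r\quad\text{on }Q_r^+\quad\text{for all dyadic }r\in[\ell,r_0L].
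\end{equation}

\smallskip\emph{Step 2: the whole disc is bonded.}
Start with the disc $D(x_0,M\ell)$, let it rest, and then enlarge it at rate $1/\rho$ to radius $r_0L/4$. For small $\eps$, \eqref{seed} gives both hypothesis (ii) of Lemma \ref{upper} and \eqref{load}. Next move and enlarge it, within $D^{-5}$, until it equals $D^{-5}$. This takes time $O(L^2)$, and we then keep it at rest. For a disc $D'$ of radius $\rho$ in this second stage, \eqref{reg} and \eqref{mono} give
\[
v\le a_1\eta_{D'}+\tau_0\sqrt L\le a_2h_1\sqrt\rho\quad\text{on }E_{D'}^{h_1},
\]
once $\tau_0$ is small in terms of $r_0$. Lemma \ref{upper} yields $v\le C\sqrt\ell$ on $D$ during $[2L^3,L^4]$.

Off $D$ the source $\sigma_L$ vanishes, so the maximum principle gives $|\vp|\le C\sqrt\ell$ everywhere at time $L^4$. The law at that time is close to $\nu$. Thus the event
\[
\mathcal G=\{|\vp_x|\le C\sqrt\ell\text{ for all }x\in\Gamma\}
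\]
has $\nu$-probability $1-O(L^{-p})$. The same holds for $\mu_y$, which is itself nearly stationary.

\smallskip\emph{Step 3: comparison with equilibrium.}
Integrating out the bulk leaves one-site terms and an interaction $-\frac12\sum J(x,\tilde x)\vp_x\vp_{\tilde x}$ on $\Gamma$. Apart from nearest-neighbour terms, $J(x,\tilde x)$ is the probability that a random walk excursion into the bulk from $x$ returns to $\Gamma$ at $\tilde x$. An excursion lasts $r$ steps or more with probability $O(r^{-1/2})$. Hence $\sum_{|\tilde x-x|\ge r}J(x,\tilde x)\le Cr^{-1/2}$.

Partition $\Gamma$ into blocks of side comparable to $k=\ell^4$. On $\mathcal G$, the interaction of a block with the others is at most $C\ell k^{d-3/2}$. Resample the blocks in turn, each together with the bulk and conditioned on $\mathcal G$. The resulting kernel $\Pi^0$ preserves $\mu_y(\cdot|\mathcal G)$. There are $O(nk^{1-d})$ blocks, so
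\[
\Pi^0(v,\cdot)\le \ee^{Cn/\ell}\,\Pi^0(v',\cdot)\qquad\text{for all }v,v'\in\mathcal G .
\]
Suppose $\nu(A)=1$. The unconditioned sweep started from $\nu$ stays in $\mathcal G$ and ends in $A$ with probability at least $\frac12$, because each resampling nearly preserves $\nu$. Hence $\Pi^0(v,A)\ge\frac12$ for some $v\in\mathcal G$, and so $\mu_y(A)\ge\frac14\ee^{-Cn/\ell}>\ee^{-\alpha}$.
\end{proof}

We return to the process $u$ in setting (S) or (K), considering only sites $|y|\le N^{3/2}$ and times up to $N^3$. Declare $(y,0)$ ready if $\sqrt NU_0(x/N)\le N^{-1/4}x_d$ on $B(y,3L)$. An event is \emph{negligible} if its probability is $O(N^{-p})$ for every $p$. Note that $\exp(-L^{1/3})$ is of this size.

\begin{prop}\label{dynb}
Let $a<K_T$, let $h$ be small and let $\tau>0$. Outside a negligible event, $u$ has the bonding property at scale $L$ with tolerance $4\tau$.
\end{prop}
\begin{proof}
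On an enlarged probability space we construct decreasing events $\Omega_j$ and, for ready pairs, cell configurations $v_j^y$. They will be independent of the noise after time $jt_L$. Write $E_y$ for the set $E$ of the cell at $y$. On the event that $\Omega_j$ holds and $(y,j)$ is ready, we require:
\begin{itemize}
\item[(a)] the sub-probability law of $v^y_j$ is at most $\ee^{2\alpha}\mu_y$, with $\alpha$ from Lemma \ref{fk};
\item[(b)] $-2L^{1/4}\le\vp\le2\tau\sqrt L$;
\item[(c)] if $y$ has low load at time $jt_L$, then $u\le v_j^y$ on $E_y$ at that time.
\end{itemize}

Let $j=0$. Outside a negligible event, $|\omega|\le\log^2N$ and a sample $v$ of $\mu_y$ satisfies \eqref{reg}. By monotonicity we can couple them so that $\omega\le v$ on $E_y$. Add to $v$ the function $N^{-1/4}x_d$, cut off near the top of the cell. Under \eqref{reg} this changes $H_y$ by $o(1)$, so (a)--(c) hold.

During step $j$, run the cell dynamics from $v_j^y$, using the Brownian motions of the period box centred at $y$. By (a) and Lemma \ref{statb}(i), $\|\hat\vp\|\le\tau_1$ at all integer times outside a negligible event. Use \eqref{path} with $\zeta=L^{1/5}$, together with (b) at early times. We find that $-3L^{1/4}\le\vp\le4\tau\sqrt L$ throughout the step, and that \eqref{reg} holds at its end. While $y$ has low load, the lower bound gives $u\le v$ on the boundary of $E_y$. By (c) and comparison, $u\le v$ on $E_y$. In particular $u\le4\tau\sqrt L$ on $D(y,L)$.

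By Lemmas \ref{restore} and \ref{fk}, the final density $\varrho$ has $\mu_y((\varrho-\ee^\alpha)_+)\le \ee^{-\beta}$. Reject the final configuration with probability $(1-\ee^\alpha/\varrho)_+$. Rejection is negligible, and the surviving law is at most $\ee^\alpha\mu_y$. Let $\Omega_{j+1}$ be $\Omega_j$ with all these failures and rejections removed, for all $y$.

If $(y',j+1)$ is ready, let $v^{y'}_{j+1}$ be the final configuration of its first bonded predecessor $(y,j)$ in a fixed ordering. All cells live on the same slab and have the same partition function. Under \eqref{reg} we have $|H_y-H_{y'}|\le CL^{d-2}$, since the discs differ in $O(L^{d-2})$ sites and the body forces differ by $O(L^{-5/2})$. The new law is thus at most $3^{d-1}\exp(\alpha+CL^{d-2})\mu_{y'}$, which gives (a). Property (b) holds because $\Phi$ changes by $O(1)$. Property (c) holds because $u\le v$ on $E_y$ and $v\ge ah\sqrt L$ outside $E_y$.

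There are only polynomially many pairs, so the union of the removed events is negligible.
\end{proof}

\begin{prop}\label{dyno}
For $b>K_T$ there is $\eps>0$ such that, outside a negligible event, $u$ has the opening property at scale $L$ at every site of $\Gamma$.
\end{prop}
\begin{proof}
By a union bound it suffices to treat $y=0$, one direction $e$ from a finite net, and one unit interval of times $t$, with $2\eps$ in the hypothesis.

\smallskip\emph{Step 1: the cracked cell.}
Choose $K_T<b_1<b$, and $h$ and $\delta\ll h^2$ as in \eqref{protrude}. Let $D=D(-(1-\delta)Le,L)$, and let $D_0$ be the concentric disc of radius $(1-2\delta)L$. The cell consists of the sites of $\Tu_D^h$, with boundary values $b\eta_e-2\eps\sqrt L$. Its potential is $\psi_-$ on $D_0$ and $\psi$ on $D\setminus D_0$. On $\Gamma\setminus D$ it is the convex potential with derivative $\max_{r'\le r}\psi'(r')$.

If $u$ satisfies the hypothesis of the opening property and $\eps$ is small, then $u>R$ on $D_0$. Hence $u$ stays above any solution $v$ of the cell dynamics that starts below it. We start $v$ from the Gibbs measure $\mu$ conditioned on $\{\max v\le-L\}$. This has density at most $\ee^\beta$ with $\beta=L^6$. Since $\mu(\max|v|>L^5)\le\exp(-cL^9)$, we may assume $\max|v|\le L^5$ under any law of density at most $\ee^{4\beta}$.

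\smallskip\emph{Step 2: nearly stationary laws are open.}
Run the dynamics from a nearly stationary law $\nu$ of density at most $\ee^{4\beta}$. The force is nonnegative on $D_0$, and elsewhere whenever $v\leq0$. So \eqref{protrude} and the maximum principle give $v\ge\Psi_{D_0}^{b_1}-C\log^2L$ after time $L^3$. Enlarge $D_0$ concentrically to $D^{-5\ell}$, and apply Lemma \ref{lower} using ($*$). It follows that $\nu(\mathcal G)=1-O(L^{-p})$, where now $\mathcal G$ is the event that
\begin{itemize}
\item $v>R$ on $D$ outside the collar $\mathcal C=D\setminus D^{-6\ell}$;
\item $v\ge c_1\sqrt L$ on $B(0,c_1L)$, and $\max|v|\le L^5$.
\end{itemize}
The constant $c_1>0$ does not depend on $\eps$. The conclusion applies to $\mu$ itself. It also applies to the Gibbs measure in which the potentials on $D$ are multiplied by $1+\theta$, for a small fixed $\theta>0$, because multiplying $\psi$ by $1+\theta$ increases $\gamma$ by at most $\theta\psi_\infty$.

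\smallskip\emph{Step 3: entropy.}
Let $\mu_0$ be the log-concave measure obtained by deleting the potentials on $D$. Then $\mu=\ee^{-\Xi}\mu_0/\mathcal Z$ with $\Xi=\sum_D(\psi_x(v_x)-\psi_x(R))/T$. Put $\alpha_0=\ell^3L^{d-2}$. On $\mathcal G$ we have $|\Xi|\le\alpha_0$ and $|\partial\Xi/\partial v_x|\le C\mathbf 1_{\mathcal C}(x)$, and off $\mathcal G$ both are polynomially bounded. By \eqref{hk}, $\langle\mathbf 1_{\mathcal C},G\mathbf 1_{\mathcal C}\rangle\le C\ell^2L^{d-2}\log L$. So \eqref{lsi} gives $\Ent(\nu|\mu_0)\le\alpha_0$.

Taking $\nu=\mu$ shows that $\mathcal Z\ge \ee^{-3\alpha_0}$, while $\mu(\mathcal G)\ge\frac12$ shows that $\mathcal Z\le2\ee^{\alpha_0}$. Hence $\Ent(\nu|\mu)\le5\alpha_0$, and Lemma \ref{restore} applies with $\alpha=6\alpha_0$. The last remark of Step 2 similarly gives $\mu_0(\ee^{-(1+\theta)\Xi})\le \ee^{C\alpha_0}$. By H\"older's inequality,
\begin{equation}\label{holder}
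\mu(A)\le \ee^{C\alpha_0}\mu_0(A)^{\theta/2}\quad\text{for every event }A.
\end{equation}

\smallskip\emph{Step 4: the pointwise bound.}
Let $\mathfrak l(v)$ be the value at $0$ of the heat flow of $v$ in the cell after time $L^{4/5}$. On $\mathcal G$ it is at least $(c_1-o(1))\sqrt L$. Under $\mu_0$ it is sub-Gaussian, with variance $O(\log L)$ if $d=2$ and $O(L^{-2/5})$ if $d=3$. In both cases a deviation of $c_1\sqrt L/8$ from the mean has probability at most $\exp(-L^{1/3}\alpha_0)$.

By \eqref{holder}, $\mu_0(\mathcal G)\ge \ee^{-C\alpha_0}$, so the mean is at least $\frac34c_1\sqrt L$. Using \eqref{holder} again,
\[
\mu(\mathfrak l<c_1\sqrt L/2)\le\exp(-cL^{1/3}\alpha_0).
\]
By Lemma \ref{restore}, for the process of Step 1 this event is negligible at each time after $t_L/2$. The forces are bounded and act only on $\Gamma$. Duhamel's formula therefore gives $v(0,t)\ge\mathfrak l(v(t-L^{4/5}))-CL^{2/5}$ outside a negligible event. Choose $\eps\le c_1/4$.
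\end{proof}

\subsection{Convergence proofs}

\begin{proof}[Proof of Theorem \ref{limit}]
We treat both settings, for later use. For large $m$, apply Proposition \ref{dynb} with $a=K_T-1/m$, a small $h_m\le1/m$ and tolerance $h_m/m$. Let $m=m(N)\to\infty$ so slowly that the failure probability is at most $N^{-2}$ and the tolerance is at least $1/\log N$. By the Borel--Cantelli lemma, almost surely the following hold for large $N$: this bonding property, the opening property for each rational $b>K_T$, and $|z|,|\omega|\le\log^2N$. We take $\zeta=C\log^2N$.

The functions $(u-z-\zeta)_+$ and $(u-z+\zeta)_-$ are subcaloric. Thus $u\ge-C\zeta$, and $u^N$ is bounded on bounded time intervals in setting (S). In setting (K), comparison with the fourth root of the caloric polynomial $1+|x'|^2+x_d(x_d+1)+2dt$ gives $u^N\le C(|x|^2+t)^{1/4}+o(1)$. Off $\Gamma$ the function $u-z$ is caloric, which gives precompactness.

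Along any subsequence, let $U(\mathbf z)$ and $V(\mathbf z)$ be the upper and lower limits of $u^N(\mathbf z')$ as $N\to\infty$ and the space-time point $\mathbf z'$ tends to $\mathbf z$. Let $P$ consist of the points with a neighbourhood in which all rescaled pairs are bonded for large $N$. Then $U$ is subcaloric. The function $V$ is supercaloric off $Z$, since the force vanishes near points where $V>0$. Quadratic barriers show that $U=0$ on $P$. They also give the required initial and boundary inequalities, except for $V\ge U_0$ on $\Gamma$.

\smallskip\emph{Condition \textup{(G3)}.}
Let $D$ be a resting disc of radius $\rho=rN$, and let $\Psi=\Psi_D^b$ with a fixed $b>K_T$. Choose $C_1$ so that $\Psi\le C_1\sqrt\rho$ on the tube. Suppose that $u\ge2C_1\sqrt\rho$ at some time on the concentric ball of radius $3\rho/2$. Since forces are bounded, $u\ge\Psi$ on the tube for a further time $t_L$.

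Let $\mathcal K$ consist of $D\setminus\Tu_D^h$ and the boundary points of the tube where $\Psi\ge0$. It has distance at least $c\rho$ from $\Gamma\setminus D$. While $u\ge C_1\sqrt\rho$ on $\mathcal K$, Lemma \ref{lower} shows that no force acts within $c\rho/2$ of $\mathcal K$. Quadratic barriers then keep $u\ge\frac32C_1\sqrt\rho$ on $\mathcal K$ for a time $\rho^2/C$. By continuity both statements hold for this time. This proves (G3). It also shows that no force acts, for a short macroscopic time, near points where $U_0>0$. Hence $V\ge U_0$ at $t=0$.

We note a consequence. At any point with $t>0$, $V$ equals its lower limit from earlier times: if that limit is positive, (G3) puts the point outside $Z$, where $V$ is supercaloric. Likewise $U$, being subcaloric, equals its upper limit from earlier times. Upper bounds for $U$ and lower bounds for $V$ that hold with a margin for $t<t_0$ thus extend, on compact sets, slightly beyond $t_0$. They then hold for $u^N$ when $N$ is large.

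\smallskip\emph{The initial set.}
Take a disc of radius $\rho=rN$ about a point of $NP_0$, with $r$ small. Since $\eta_D\ge x_d/\sqrt{2\rho}$, we have $u(0)\le\frac12a_0\eta_D+\zeta$ on $E_D^{h_1}$. Condition \eqref{load} holds for a short macroscopic time because $U\le U_0$ at $t=0$. Lemma \ref{upper}(i) gives $P\supset P_0\times\{0\}$.

\smallskip\emph{Condition \textup{(G1)}.}
Given $a$ as in (G1), choose $a<a_0<a_1<K_T$, then $h_1$, and then $\delta$ with $a(h_1+\sqrt\delta)<a_0h_1$. In blown-up coordinates, let a unit disc rest with centre $2e$ during $[-4,-3]$, move at unit speed to $(1-\delta)e$, and rest again. By \eqref{mono}, $\eta_e\le\eta_D+\sqrt\delta$. For small $r$ and then large $N$, the hypotheses of (G1) give hypothesis (ii) of Lemma \ref{upper}, and \eqref{load} until slightly after $t_0$. The final disc contains $x_0$ in its interior, so $z_0\in P$.

\smallskip\emph{Condition \textup{(G2)}.}
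Choose a rational $b_1\in(K_T,b)$, and $h,\delta$ as in \eqref{protrude}. Let a unit disc rest with centre $-3e$ during $[-4,-3]$, move to $-(1-\delta)e$, and rest again. During the first rest, $\Psi_D^{b_1}<b\eta_e$ on the closed tube. On the boundary of the tube this holds at all times, by \eqref{protrude}. For small $r$ and large $N$, Lemma \ref{lower} applies until slightly after $t_0$. It gives $V_r(0,0)\ge b_1\sqrt\delta>0$.

Along a convergent subsequence $U=V$ off $\Gamma$, so the limit is a Griffith evolution. The last assertion of the theorem follows from Theorem \ref{comp}, proved below.
\end{proof}

The remaining proofs rest on the fact that the fronts of ordered sub- and supersolutions cannot touch. We first record two boundary estimates. Let $q(x',t)$ be the signed distance to a smoothly moving front through $z_0$. Put $\eta=\eta(q,x_d)$ and $F=\{x_d=0,\ q\ge0\}$. Let $Q_r^-=B(x_0,r)\times(t_0-r^2,t_0)$ and
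\[
A_r=\{x\in B(x_0,r/2):x_d>r/4\}\times(t_0-r^2/2,t_0-r^2/4).
\]
Since $|\partial_q\eta|=2\eta|\nabla\eta|^2$, for small $r$ the function $\eta+\eta^2$ is subcaloric and $\eta-\eta^2$ is supercaloric in $Q_r^-\setminus F$. If $w\ge0$ is supercaloric there, then
\begin{equation}\label{hopf}
w\ge c\,r^{-1/2}\Big(\frac1{|A_r|}\int_{A_r}w\Big)\eta\quad\text{in }Q^-_{r/4}.
\end{equation}
If instead $w\le1$ is subcaloric and nonpositive on $F$, then
\begin{equation}\label{hopf2}
w\le Cr^{-1/2}\eta\quad\text{in }Q_{r/4}^-.
\end{equation}

To prove these, fix $(x_*,t_*)\in Q_{r/4}^-$ and use the subcaloric function
\[
\pi_*=r^{-3/2}\big(2dx_d^2-|x'-x_*'|^2-(t_*-t)\big)
\]
on the cylinder $\{|x'-x_*'|<r/8,\ 0\le t_*-t<r^2/64,\ x_d<\theta r\}$. For small fixed $\theta$ it is at most $-c\sqrt r$ on the side and the base, and nonpositive on $\Gamma$. For \eqref{hopf}, the weak Harnack inequality bounds $w$ from below on $\{x_d\ge\theta r\}$, and we compare with a multiple of $\eta+\eta^2+C\pi_*$. For \eqref{hopf2}, compare with a multiple of $C(\eta-\eta^2)-\pi_*$. In both cases evaluate at $x'=x_*'$, $t=t_*$.

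\begin{lemma}\label{contact}
Let $(U,P)$ be a subsolution and $V$ a supersolution. Let $q^\pm$ define smoothly moving fronts through $z_0$, with the same gradient $e$ there. Suppose that in some $Q_r^-$ we have $U\le V$, with strict inequality off $\Gamma$, and that within $\Gamma$,
\[
\{q^+\ge0\}\subset P,\qquad\{q^-<0\}\cap Z=\emptyset .
\]
Then $z_0\in P$ or $V(z_0)>0$.
\end{lemma}
\begin{proof}
Suppose not. Let $\eta^\pm=\eta(q^\pm,x_d)$ and $\Phi^\pm=\eta^\pm\mp(\eta^\pm)^2$. Both functions blow up to $\eta_e$. Let $a_r$ be the least and $b_r$ the greatest constant such that $U\le a_r\Phi^+$ and $V\ge b_r\Phi^-$ in $Q_r^-$. These are monotone in $r$, and $a_r$ is finite by \eqref{hopf2}. Conditions (G1) and (G2) give $b_r\le K_T\le a_r$.

By \eqref{hopf} at one fixed scale, $V-U\ge c\eta^-$ near $z_0$. Hence, for all small $r$,
\[
(a_r\Phi^+-U)+(V-b_r\Phi^-)\ge c\eta^--o(\sqrt r)\ge c'\sqrt r\quad\text{on }A_r .
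\]
Each bracket is nonnegative, and supercaloric off its own set $F$. One of them has mean at least $c'\sqrt r/2$ on $A_r$. So \eqref{hopf} gives $a_{r/4}\le a_r-c''$ or $b_{r/4}\ge b_r+c''$, with $c''>0$ independent of $r$. Iterating contradicts $b_r\le a_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Let $(U,P)$ belong to the smaller data and $V$ to the larger. By the maximum principle it suffices to prove $Z\subset P$. Suppose this fails before some time $t_2$. For a vector $(y,\sigma)\in\R^{d-1}\times\R$ put $[y,\sigma]=(|y|^8+\sigma^2)^{1/2}$. Let $(\tilde U,\tilde P)$ denote any translate of $(U,P)$ by a vector of size at most $\eps$ in this sense.

\smallskip\emph{Step 1: small translates stay below $V$.}
By strict ordering there are $t_1>0$ and a smooth compact set $F\subset\Gamma$ with $Z\cap\{t\le2t_1\}\subset F\times[0,2t_1]\subset P$. For small $\eps$ and $\eps\le t\le t_1+\eps$, the function $\tilde U-V$ is subcaloric off $F$ and nonpositive on $F$. It is at most $-c$ at the top of the slab, and at most $o(1)$ at time $\eps$.

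At time $t_1+\eps$ it is thus at most $o(1)w_1-cw_2$. Here $w_1,w_2$ are the values at time $t_1$ of the solutions that vanish on $F$ and have initial and top values $(1,0)$ and $(0,1)$. By \eqref{hopf}, \eqref{hopf2} and the classical Hopf lemma, $w_1\le Cw_2$. So $\tilde U\le V$ at time $t_1+\eps$. This persists up to time $t_2$ as long as $Z\subset\tilde P$, and the inequality is strict off $\Gamma$.

\smallskip\emph{Step 2: the first contact.}
Let $\mathbf z'=(x_0,t_*)$ be an earliest point of $Z$ for which some $\mathbf z\in(\Gamma\times[0,\infty))\setminus P$ has $[\mathbf z-\mathbf z']\le\eps$. For small $\eps$ we have $t_1+\eps<t_*\le t_2$. By the weak Harnack inequality and (G3), $\mathbf z'$ is a limit of earlier points of $Z$. Hence $[\mathbf z-\mathbf z']=\eps$, and
\[
\{[\,\cdot-\mathbf z']<\eps\}\subset P,\qquad\{[\,\cdot-\mathbf z]\le\eps,\ t<t_*\}\cap Z=\emptyset .
\]
Suppose first that $\mathbf z$ and $\mathbf z'$ have different spatial positions. Translate $(U,P)$ so that $\mathbf z$ moves to $\mathbf z'$. The two sets above then define smooth fronts $q^\pm$ that are tangent at $\mathbf z'$. After replacing $q^+$ by $q^+-(t_*-t)$, Step 1 and Lemma \ref{contact} give a contradiction.

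Suppose next that $\mathbf z=(x_0,t_*+\eps)$. Then $P$ contains the points with $|x-x_0|^8<\eps\sigma$ at a time $\sigma<\eps$ before $\mathbf z$. Fix $M$. At a time $Mr^2$ before $\mathbf z$, the function $U$ has vanished on $\Gamma\cap B(x_0,cr^{1/4})$ for a time at least $r^{1/2}$. So $U\le Cr^{-1/4}x_d$ on half of this ball. Since $U$ is bounded and subcaloric, $U\le Cr^{3/4}$ on $B(x_0,Mr)$ for the remaining time. Thus $U\preceq0$ at $\mathbf z$, and (G1) gives $\mathbf z\in P$, a contradiction.

Suppose finally that $\mathbf z=(x_0,t_*-\eps)$. Then $V$ is supercaloric in $\{|x-x_0|^8<\eps(t_*-t)\}$ near $\mathbf z'$, and $V\ge cx_d$ by Hopf's lemma. The weak Harnack inequality gives $V\ge cr$ on $B(x_0,r)$ at time $t_*-Cr^8$. Condition (G3) with radius $r^3$ gives $V(\mathbf z')>0$, again a contradiction.

\smallskip\emph{Step 3: uniqueness.}
In a strictly increasing family, the values of the evolutions at a fixed interior point span ordered intervals with disjoint interiors. Only countably many of these are nondegenerate. Apply this at a countable dense set of points.
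\end{proof}

\begin{proof}[Proof of Theorem \ref{tip}]
The proof of Theorem \ref{limit} is unchanged if we rescale by any $N'$ with $\log N'/\log N\to1$. Define $U$, $V$ and $P$ by taking limits over all such pairs $(N,N')$. Since $\eta_{e_1}$ is homogeneous, they form a subsolution and a supersolution with initial value $K\eta_{e_1}$. By construction they are invariant under parabolic scaling, and $P\subset Z$. The maximum principle applies to them because they grow polynomially.

The set $P$ contains a neighbourhood of $x=e_1$, $t=0$, and $V>0$ near $x=-e_1$, $t=0$. Hence
\[
X^+=\max\{x_1:(x_1e_1,1)\notin P\},\qquad X^-=\min\{x_1:(x_1e_1,1)\in Z\}
\]
are finite, and $X^-\le X^+$.

Take $(U,P)$ from one realisation with load $K$, and $V$ from another with load $K'\ge K$. Suppose that $m=X^+-X^->0$, and let $\tilde U=U(\cdot+me_1,\cdot)$. Then $X^+\sqrt t-m<X^-\sqrt t$ for $t<1$, with equality at $t=1$. So $Z\subset\tilde P$ before time $1$. The initial values are strictly ordered off $\Gamma$, so $\tilde U\le V$ before time $1$, strictly off $\Gamma$. Lemma \ref{contact} at $(X^-e_1,1)$ gives a contradiction. It follows that $X^+=X^-=:X(K)$ is deterministic and nondecreasing in $K$.

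For every $m>0$ the maximum principle now gives $U(\cdot+me_1,\cdot)\le V$ at all times. By interior continuity $U=V$ off $\Gamma$, and this function solves the stated mixed problem. The bounds on $\Gamma$ follow from the definition of $V$, the bonding property and $u\ge-C\log^2N$.

It remains to find the sign of $X$. The stationary field $K_T\eta_{e_1}(\cdot-Xe_1)$ is a supersolution, and a subsolution with bonded set $\{x_1>X\}$. If $X<0$ and $K\ge K_T$, it lies below $V$ before time $1$, strictly off $\Gamma$, and the fronts touch at $(Xe_1,1)$. This contradicts Lemma \ref{contact}. If $X>0$ and $K\le K_T$, it lies above $U$ in the same way, with the same contradiction. If $X=0$, the maximum principle gives $U\le K\eta_{e_1}\le V$, and (G1) and (G2) at $(0,1)$ force $K=K_T$. Thus $X(K)$ has the sign of $K-K_T$.
\end{proof}

\end{document}
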